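\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}

\title[Embedding subspaces of $L_p$]{How many coordinates does a subspace of $L_p$ need?}
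\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been known since the work of Bourgain, Lindenstrauss and Milman that an $n$-dimensional subspace of $L_p$ embeds almost isometrically into $\ell_p^N$, where $N$ exceeds $n^{\max(1,p/2)}$ only by logarithmic factors. Are these factors necessary? We prove that they are not, for any $0<p<\infty$. Distortion $1+\e$ is achieved with $N = O(n/\e^2)$ if $p \le 2$ and with $N = O(n^{p/2}/\e^5)$ if $p>2$. The dependence on $n$ is optimal, and the embedding consists in selecting and reweighting coordinates. The proof resembles a scheme of separation and random selection which R.~Vershynin used for covariance estimation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Embedding problem for subspaces of $L_p$}
A finite dimensional space of functions can be described, up to a small error, by finitely many values of those functions. The number of values needed to preserve the $L_p$ norm is studied in Banach space theory as an embedding problem \cite{JS}, in approximation theory as sampling discretization \cite{DKT}, and in computer science as sparsification \cite{BSS, CP}. All spaces in this paper are real.

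\begin{problem}
Find the smallest $N = N_p(n,\e)$ such that every $n$-dimensional subspace of $L_p$ embeds linearly into $\ell_p^N$ with distortion at most $1+\e$.
\end{problem}

\subsection{Two obstructions}
The Euclidean space $\ell_2^n$ is isometric to a subspace of every $L_p$. For $p>2$, it embeds into $\ell_p^N$ with bounded distortion only if $N \gtrsim_p n^{p/2}$, see \cite{BDGJN}. Since also $N \ge n$, we have
\begin{equation} \label{lower}
N_p(n,\e) \gtrsim_p n^{\max(1,p/2)} \quad \text{for } \e \in (0,1).
\end{equation}

The second obstruction concerns the usual method of proof, which is to choose the coordinates independently at random. If the subspace is spanned by $n$ disjointly supported functions, the sample has to meet all $n$ supports. This takes at least of order $n \log n$ draws, whatever density is used. So independent sampling cannot attain \eqref{lower} for $p \le 2$, although $n$ well chosen points are enough in this example.

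\subsection{Known upper bounds}
We describe the known results for fixed $p$ and $\e$. G.~Schechtman \cite{S1} obtained the polynomial bound $n^{\max(2,1+p/2)}$. J.~Bourgain, J.~Lindenstrauss and V.~Milman \cite{BLM} matched \eqref{lower} up to logarithmic factors for $p \ge 1$. For $p>2$ their bound is
$$
N = O(n^{p/2} \log n).
$$
M.~Talagrand proved that $N = O(n \log n)$ for $p=1$ \cite{T1}, and that
$$
N = O\big(n \log n \, (\log\log n)^2\big)
$$
for $1<p<2$ \cite{T2}. Bounds with logarithmic factors for $p<1$ are due to G.~Schechtman and A.~Zvavitch \cite{SZ}. For later work on random sampling, see \cite{CP, WY, DKM}.

The logarithms have been removed for some special exponents. For $p=2$, J.~Batson, D.~Spielman and N.~Srivastava \cite{BSS} showed that $O(n/\e^2)$ reweighted coordinates suffice. By applying this theorem to products of $p/2$ functions, G.~Schechtman \cite{S2} obtained $N = O(n^{p/2}/\e^2)$ for even integers $p$. For $p=1$, V.~Reis and T.~Rothvoss \cite{RR2} recently obtained a bound linear in $n$. To our knowledge, the order of $N_p(n,\e)$ in $n$ was not known for the other exponents.

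\subsection{The optimal dimension}
We show that \eqref{lower} is sharp for every $p$.

\begin{theorem} \label{main}
Let $0<p<\infty$ and $\e \in (0,1)$, and let $X$ be an $n$-dimensional subspace of $\R^m$. There exist weights $w_1,\ldots,w_m \ge 0$, at most $N$ of which are nonzero, such that
\begin{equation} \label{sparsifier}
\Big| \sum_{i=1}^m w_i |v(i)|^p - \|v\|_p^p \Big| \le \e \|v\|_p^p \quad \text{for all } v \in X,
\end{equation}
where
$$
N \lesssim_p \frac{n}{\e^2} \quad \text{if } p \le 2, \qquad
N \lesssim_p \frac{n^{p/2}}{\e^5} \quad \text{if } p > 2.
$$
\end{theorem}

\begin{corollary} \label{embedding}
The same bounds hold for $N_p(n,\e)$. In particular, for fixed $0<p<\infty$ and $\e \in (0,1)$, the quantity $N_p(n,\e)$ has exact order $n^{\max(1,p/2)}$.
\end{corollary}

\begin{remarks}
1. We write $a \lesssim_p b$ if $a \le C_p b$, where $C_p$ depends on $p$ alone. In particular, the bounds do not involve $m$.

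2. The proof does not use the results of \cite{BSS, S2, RR2}. For $p=2$ it gives a short proof that spectral sparsifiers of size $O(n/\e^2)$ exist.

3. We do not claim that the exponent $5$ is optimal. It can be replaced by $2$ if logarithmic factors are allowed \cite{WY}, or if $p$ is even \cite{S2}. Nor do we claim an efficient algorithm for finding the weights.
\end{remarks}

\subsection{Organization of the paper}
Section~\ref{s: outline} explains the method and lists the known results that we use. Section~\ref{s: separation} reduces the theorem to a question about sign vectors, which Section~\ref{s: small p} answers for $p \le 2$. The case $p>2$ requires more work. In Section~\ref{s: orthogonality} we make the coordinate functionals almost orthogonal, and in Section~\ref{s: structure} we deduce a structure theorem for vectors of small $\ell_p$ norm. It is applied to sign vectors in Section~\ref{s: large p}. Section~\ref{s: conclusion} completes the proof.

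\section{Outline of the method and preliminaries} \label{s: outline}

As in \cite{T1}, it is enough to discard a fixed proportion of the coordinates with a small error, and then to iterate. As in \cite{RR1}, we do this with weights $1+t(i)$, where $t \in [-1,1]^m$ has many coordinates equal to $-1$. We find $t$ by maximizing a linear functional $\ip{t}{s}$ over the admissible vectors, a device from discrepancy theory due to R.~Eldan and M.~Singh \cite{ES}. The difficulty is to show that for some sign vector $s$ the maximizer lies on many facets of the cube.

\subsection{Separation and random selection}
Our approach resembles the decoupling principle of R.~Vershynin \cite[Proposition~4.1]{V}. There, a bad event for a random sample is witnessed by a vector, and the possible witnesses are too numerous for a union bound. A separation argument writes the witness as a convex combination. Maurey's empirical method \cite{Pi} then replaces it by a much simpler random vector, which still works for most indices of a suitable set. The simple witnesses can be counted.

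Our argument has three analogous steps. If the maximizer lies on few facets, separation shows that on most coordinates
$$
s = y-y', \quad \text{where } y = \sum_l |v_l|^p, \quad y' = \sum_l |v_l'|^p, \quad v_l, v_l' \in X.
$$
The number of terms is not under control, so we simplify these sums at random. For $p \le 2$ we combine all the $v_l$ into a single vector of $X$, using $p$-stable coefficients. (Stable variables are a classical tool in embedding problems, see \cite{JS}.) The new witness has only $2n$ parameters, which is too few to account for a typical $s$.

\subsection{Structure of the terms}
For $p>2$ there are no stable variables, and we use Maurey's method in its original form. Let $X$ be the range of a matrix $A$, and write $v_l = Ax_l$. As in \cite{V}, each selected vector $x_l$ can be replaced by a short combination of the rows of $A$. Naming a row takes $\log m$ bits, and this would bring back the logarithmic factor.

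Suppose, however, that the Gram matrix of the rows is sparse. Then $v_l$ splits into disjointly supported pieces, and within a piece each row is named cheaply as a neighbor of another. Moreover, the sum $\sum_l |v_l|^p$ does not depend on how the pieces are grouped into the vectors $v_l$. So the positions of the pieces form an unordered collection, which is also cheap to describe.

In \cite{V}, almost orthogonality of the rows comes from their independence. Here we have to create it. We modify $A$ so that its Gram matrix is a sparse matrix plus a small remainder, simultaneously at several levels of sparsity.

\subsection{Notation and preliminaries}
We let $[m] = \{1,\ldots,m\}$, and $\log$ denotes the logarithm to the base $2$. Scalar functions act on vectors coordinatewise. Matrices carry the Hilbert--Schmidt inner product and norm $\|\cdot\|_\HS$, and $\|\cdot\|_{r \to r'}$ is the operator norm from $\ell_r$ to $\ell_{r'}$. In the proofs, implicit constants may depend on $p$.

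Besides the minimax theorem and the Riesz--Thorin theorem, we use the following results.

\begin{theorem}[Rademacher averages] \label{rademacher}
Let $s$ be uniformly distributed in $\{-1,1\}^m$.

(i) (See \cite[Section~8.3]{V2}.) If a family $\mathcal{F}$ of subsets of $[m]$ has VC dimension at most $d$, where $d \ge 1$, then
$$
\E \max_{F \in \mathcal{F}} \Big| \sum_{i \in F} s(i) \Big| \lesssim \sqrt{dm}.
$$

(ii) (See \cite[Theorem~4.12]{LT}.) If $\psi$ is $L$-Lipschitz, $\psi(0)=0$, and $H \subset \R^m$ is bounded, then
$$
\E \sup_{g \in H} |\ip{s}{\psi(g)}| \le 2L \, \E \sup_{g \in H} |\ip{s}{g}|.
$$
\end{theorem}

\begin{theorem}[Lewis \cite{Le}] \label{lewis}
Let $p>2$. Every $n$-dimensional subspace of $\R^m$ is the range of an $m \times n$ matrix whose rows $a_i$ satisfy $\sum_i \|a_i\|_2^{p-2} a_i \otimes a_i = I$.
\end{theorem}

\begin{theorem}[Banaszczyk \cite{Ba}] \label{banaszczyk}
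Let $K \subset \R^d$ be a convex body of standard Gaussian measure at least $1/2$. For any finite sequence of vectors $q_l$ in the Euclidean unit ball, there are signs $\chi_l$ such that $\sum_l \chi_l q_l \in 5K$.
\end{theorem}

Taking for $K$ an intersection of slabs and a large ball gives the following standard consequence, cf.\ \cite{MNT}. If $P$ has at most $r$ rows, and all rows of $P$ and $Q$ have squared norms at most $\lambda$, then
\begin{equation} \label{balancing}
\|PQ^T \chi\|_\infty \lesssim \lambda \sqrt{\log 2r} \quad \text{for some sign vector } \chi.
\end{equation}

\section{Separation} \label{s: separation}

Fix an $n$-dimensional subspace $X$ of $\R^m$. Let $\cC$ be the set of all finite sums $\sum_l |v_l|^p$ with $v_l \in X$. This is the convex cone generated by the compact subset $\{|v|^p : v \in X, \ \|v\|_p=1\}$ of the standard simplex, so it is closed.

We call $s \in \{-1,1\}^m$ {\em $\eta$-representable} if there exist $y,y' \in \cC$ such that
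\begin{equation} \label{representable}
\|y+y'\|_1 \le \frac{m}{\eta}, \qquad
\big| \{ i : y(i)-y'(i) = s(i) \} \big| \ge \frac{7m}{8}.
\end{equation}

\begin{proposition}[Separation] \label{separation}
Let $\eta \in (0,1)$, and suppose that some sign vector is not $\eta$-representable. Then \eqref{sparsifier} holds with $\e=\eta$ for some weights $w_i \in [0,2]$, at least $m/16$ of which vanish.
\end{proposition}

\begin{proof}
Let $s$ be such a sign vector. For $t \in [-1,1]^m$ and $y,y' \in \cC$, put
$$
L(t;y,y') = \ip{t}{s-y+y'} + \eta \|y+y'\|_1.
$$
This function is affine in $t$. It is also affine in $(y,y')$, because vectors in $\cC$ are nonnegative. Its infimum over $(y,y')$ equals $\ip{t}{s}$ if
\begin{equation} \label{admissible}
|\ip{t}{u}| \le \eta \|u\|_1 \quad \text{for all } u \in \cC,
\end{equation}
and equals $-\infty$ otherwise. Its maximum over $t$ equals
$$
\|s-y+y'\|_1 + \eta\|y+y'\|_1,
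$$
which is coercive and so attains a minimum on $\cC \times \cC$. By the minimax theorem, $L$ has a saddle point $(t;y,y')$.

At this point $t$ satisfies \eqref{admissible}, and $\eta\|y+y'\|_1 \le \ip{t}{s} \le m$. Since $t$ maximizes $\ip{\cdot}{s-y+y'}$ on the cube, we have $y(i)-y'(i) = s(i)$ whenever $|t(i)|<1$. As $s$ is not $\eta$-representable, more than $m/8$ coordinates of $t$ equal $\pm 1$. Replacing $t$ by $-t$ if necessary, we may assume that at least $m/16$ of them equal $-1$. Set $w_i = 1+t(i)$ and apply \eqref{admissible} to $u=|v|^p$.
\end{proof}

\section{Sign vectors for $p \le 2$} \label{s: small p}

\begin{proposition} \label{small p}
Let $0<p \le 2$, and let $C_p$ be sufficiently large. If $\eta := C_p (n/m)^{1/2} < 1$, then some sign vector is not $\eta$-representable.
\end{proposition}

\begin{proof}
{\bf Step 1: simple witnesses.}
Let $\cS$ be the set of vectors $\sign(|z|-|z'|)$ with $z,z' \in X$, where $\sign 0 = 0$. The sets $\{i : z(i)>0\}$, $z \in X$, form a class of VC dimension at most $n$. The set
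$$
\{ |z|>|z'| \} = \{ (z-z')(z+z')>0 \}
$$
is a union of two intersections of two such sets. By the Sauer--Shelah lemma, the sets $\{|z|>|z'|\}$ form a class of VC dimension $O(n)$. Each vector in $\cS$ is a difference of two indicators from this class. If $H$ is the convex hull of $\cS$, then Theorem~\ref{rademacher}(i) gives
\begin{equation} \label{width}
\E \sup_{g \in H} |\ip{s}{g}| \lesssim \sqrt{nm}.
\end{equation}

\smallskip
{\bf Step 2: randomization.}
Let $s$ be $\eta$-representable, with $y = \sum_l |v_l|^p$ and $y' = \sum_l |v_l'|^p$ as in \eqref{representable}. Let $\zeta_l, \zeta_l'$ be independent copies of a $p$-stable variable $\zeta$, whose characteristic function is $\exp(-|t|^p)$. The random vectors
$$
Z = \sum_l \zeta_l v_l, \qquad Z' = \sum_l \zeta_l' v_l'
$$
are independent and belong to $X$. The variable $|Z(i)|^p$ has the distribution of $y(i)|\zeta|^p$, and similarly for $Z'$. Put
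$$
g = \E \sign(|Z|-|Z'|) \in H.
$$

Let $\xi,\xi'$ be independent copies of $\ln |\zeta|^p$. We claim that
\begin{equation} \label{collision}
\P\{ |\xi-\xi'|<u \} \gtrsim u \quad \text{for } 0<u \le 1.
\end{equation}
Indeed, fix a bounded interval that contains $\xi$ with probability at least $1/2$, and cover it by $O(1/u)$ disjoint intervals shorter than $u$. By the Cauchy--Schwarz inequality, $\xi$ and $\xi'$ fall into the same interval with probability $\gtrsim u$.

By \eqref{representable} and Markov's inequality, at least $3m/4$ indices satisfy both $y(i)-y'(i)=s(i)$ and $y(i)+y'(i) \le 8/\eta$. Consider such an index, say with $s(i)=1$. If $y'(i)=0$ then $g(i)=1$. Otherwise $\lambda := \ln(y(i)/y'(i)) \ge 1/y(i) \ge \eta/8$, and the symmetry of $\xi-\xi'$ together with \eqref{collision} yields
$$
g(i) = \E \sign(\lambda+\xi-\xi') \ge \P\{|\xi-\xi'|<\lambda\} \ge c_p \eta
$$
for some $c_p \in (0,1)$. The case $s(i)=-1$ is symmetric. Thus $s(i)g(i) \ge c_p\eta$ for at least $3m/4$ indices.

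\smallskip
{\bf Step 3: comparison.}
Let $\psi(u)$ be the number $u/(c_p\eta)$ truncated to $[-1,1]$. By Step~2, for every $\eta$-representable $s$ there is $g \in H$ with $\ip{s}{\psi(g)} \ge 3m/4 - m/4$. If all sign vectors were $\eta$-representable, Theorem~\ref{rademacher}(ii) and \eqref{width} would give $m/2 \lesssim \sqrt{nm}/\eta = m/C_p$. This is false for large $C_p$.
\end{proof}

\section{Almost orthogonality} \label{s: orthogonality}

The following setting is used in this section and the next. We fix $p>2$ and a positive integer $k$, and implicit constants may depend on both. The number $\g>0$ is sufficiently small in terms of $p$ and $k$, and
$$
\La = \lceil \g^{-1/k} \rceil, \qquad R_j = 2^{\La^{j+1}}.
$$
In particular, we may assume that $\La \ge 12$ and $2^{-\La/p} \le \g^9$. We consider an $m \times n$ matrix $A$ with $\|A\|_\HS^2 \le m$, and the set
$$
\cD = \{ x \in \R^n : \|x\|_2 \le 1, \ \|Ax\|_p \le \g^{-3} \}.
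$$

For $x \in \cD$, an average of very many coordinates of $Ax$ is small. We are therefore free to subtract from each row of $A$ an average of many other rows. The next lemma uses this freedom to remove most of the correlations between rows.

\begin{lemma}[Almost orthogonality] \label{orthogonality}
There exist an $m \times n$ matrix $B$, a set $\Omega \subseteq [m]$ with $m-|\Omega| \lesssim m/\La$, and matrices $S_j, P_j, Q_j$ for $1 \le j \le k+1$, with the following properties.

(i) $\|Ax-Bx\|_\infty \le \g$ for $x \in \cD$. The rows of $B$ indexed by $\Omega$ have squared norms at most $\La$.

(ii) $S_j$ has at most $R_j$ nonzero entries in each row and each column.

(iii) The rows of $P_j$ and $Q_j$ indexed by $\Omega$ have squared norms at most $\La^{1-2j}$.

(iv) The entries of $BB^T - S_j - P_jQ_j^T$ on $\Omega \times \Omega$ are at most $\g^3$ in absolute value.
\end{lemma}

\begin{proof}
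{\bf Step 1: a family of projections.}
For $0<\theta \le 1/p$, let $\cK_\theta$ be the set of $m \times m$ matrices $K$ with $\|K\|_{p \to 1/\theta} \le \g^4$. These sets are compact, convex and symmetric, and they decrease as $\theta$ increases. Choose $K_\theta \in \cK_\theta$ to minimize $\|A-KA\|_\HS$, and put $B_\theta = (I-K_\theta)A$. Then
\begin{equation} \label{B close}
\|B_\theta\|_\HS^2 \le m, \qquad \|Ax-B_\theta x\|_\infty \le \g \quad \text{for } x \in \cD.
\end{equation}
The optimality of $K_\theta$ gives
\begin{equation} \label{optimality}
|\ip{B_\theta}{KA}| \le \ip{B_\theta}{A-B_\theta} \le m/4 \quad \text{for } K \in \cK_\theta.
\end{equation}
Let $\theta<\theta'$. Taking $K=K_{\theta'}$ in \eqref{optimality}, we get $\ip{B_\theta}{B_{\theta'}-B_\theta} \ge 0$. Hence
\begin{equation} \label{pythagoras}
\|B_{\theta'}-B_\theta\|_\HS^2 \le \|B_{\theta'}\|_\HS^2 - \|B_\theta\|_\HS^2.
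\end{equation}

Call an $m \times m$ matrix $Y$ {\em $R$-spread} if its entries are at most $1/R$ in absolute value, and its rows and columns have $\ell_1$ norms at most $1$. Such a matrix satisfies $\|Y\|_{1 \to \infty} \le 1/R$, and $\|Y\|_{r \to r} \le 1$ for all $r \ge 1$. By the Riesz--Thorin theorem, $\|Y\|_{1/\theta' \to 1/\theta} \le R^{-(\theta'-\theta)}$. Since $\|I-K_{\theta'}\|_{p \to 1/\theta'} \le 2$, it follows that
$$
\|Y(I-K_{\theta'})\|_{p \to 1/\theta} \le 2R^{-(\theta'-\theta)}.
$$
Now $\ip{Y}{B_\theta B_{\theta'}^T} = \ip{B_\theta}{Y(I-K_{\theta'})A}$, so \eqref{optimality} implies
\begin{equation} \label{spread}
|\ip{Y}{B_\theta B_{\theta'}^T}| \le m \g^{-4} R^{-|\theta-\theta'|}.
\end{equation}
By transposition, this also holds for $\theta>\theta'$.

\smallskip
{\bf Step 2: averaging.}
Let $B$ be the average of the matrices $B_\theta$ over the grid $\theta = l/(p\La^{k+1})$, $1 \le l \le \La^{k+1}$. By convexity, $B$ also satisfies \eqref{B close}.

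Fix $j$ and put $J=\La^j$. Divide the grid into $J$ consecutive blocks of equal size, and let $F_r$ be the average of $B_\theta$ over the $r$-th block. Then
$$
BB^T = J^{-2} \sum_{r,r'=1}^J F_r F_{r'}^T.
$$
If $|r-r'| \ge 2$, the parameters in the two blocks differ by at least $1/(pJ)$. As $R_j^{-1/(pJ)} = 2^{-\La/p} \le \g^9$, we obtain from \eqref{spread} that
\begin{equation} \label{far blocks}
|\ip{Y}{F_rF_{r'}^T}| \le \g^5 m \quad \text{if $|r-r'| \ge 2$ and $Y$ is $R_j$-spread}.
\end{equation}

\smallskip
{\bf Step 3: the terms near the diagonal.}
Let $|r-r'| \le 1$. Put $(u,u') = (r+3,r+6)$ if $r \le J/2$, and $(u,u') = (r-3,r-6)$ otherwise. We write
$$
F_rF_{r'}^T = (F_r-F_u)(F_{r'}-F_{u'})^T + F_rF_{u'}^T + F_uF_{r'}^T - F_uF_{u'}^T.
$$
Estimate \eqref{far blocks} applies to the last three terms.

Form $P_j$ by placing side by side the matrices $(F_r-F_u)/J$, one for each pair with $|r-r'| \le 1$. Form $Q_j$ in the same way from the matrices $(F_{r'}-F_{u'})/J$. By \eqref{pythagoras} and convexity, both $\|F_r-F_u\|_\HS^2$ and $\|F_{r'}-F_{u'}\|_\HS^2$ are bounded by the increment of $\|B_\theta\|_\HS^2$ over the blocks within distance $6$ of $r$. This function of $\theta$ is nondecreasing with values in $[0,m]$, so the increments sum to $O(m)$. Therefore
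\begin{equation} \label{PQ}
\|P_j\|_\HS^2 + \|Q_j\|_\HS^2 \lesssim m \La^{-2j}.
\end{equation}
By \eqref{far blocks}, the matrix $\tilde S_j = BB^T - P_jQ_j^T$ satisfies
\begin{equation} \label{S spread}
|\ip{Y}{\tilde S_j}| \le 3\g^5 m \le \g^4 m \quad \text{for every $R_j$-spread $Y$}.
\end{equation}

\smallskip
{\bf Step 4: removal of exceptional indices.}
Among the positions where $|\tilde S_j|>\g^3$, choose a maximal set $E_j$ that has at most $R_j$ elements in each row and each column. Let $S_j$ equal $\tilde S_j$ on $E_j$ and zero elsewhere. Then (ii) holds.

The matrix $Y = R_j^{-1}\sign(S_j)$ is $R_j$-spread, so \eqref{S spread} gives $|E_j| \le \g m R_j$. Hence at most $2\g m$ indices label a row or column with exactly $R_j$ elements of $E_j$. We discard these indices. By maximality, every remaining position with $|\tilde S_j|>\g^3$ belongs to $E_j$, which proves (iv).

We also discard the indices of the rows that violate the norm bounds in (i) or (iii). By \eqref{B close}, \eqref{PQ} and Markov's inequality, there are $O(m/\La)$ of them. We do this for every $j$, and let $\Omega$ be the set of remaining indices.
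\end{proof}

\section{Structure of vectors with small $\ell_p$ norm} \label{s: structure}

By a {\em dictionary} we mean an at most countable family of nonzero vectors $u \in \R^m$, called {\em atoms}, with costs $c(u) \ge 1$ such that
\begin{equation} \label{kraft}
\sum_{u :\, u(i) \ne 0} 2^{-c(u)} \le 1 \quad \text{for every } i \in [m].
\end{equation}
A vector may occur in the family more than once. One can think of $c(u)$ as the number of bits needed to specify $u$ when one point of its support is known. The important feature of the following result is that the cost does not depend on $m$ or $n$.

\begin{proposition}[Structure] \label{structure}
In the setting of Section~\ref{s: orthogonality}, there exist a set $\Omega \subseteq [m]$ with $m-|\Omega| \lesssim \g^{1/k} m$ and a dictionary with the following property. For every $x \in \cD$ there is a sum $V$ of disjointly supported atoms, of total cost $O(\g^{-2-4/k})$, such that
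$$
|(Ax)(i) - V(i)| \lesssim \g \quad \text{for all } i \in \Omega.
$$
\end{proposition}

We need two elementary facts about dictionaries. The first is proved by the usual method of counting connected sets through their spanning trees.

\begin{lemma}[Merging] \label{merging}
Let $\cA$ be a dictionary whose atoms have supports of size at most $R$. There is a dictionary $\cA'$ such that every sum of $r$ atoms of $\cA$ (repetitions allowed) with total cost $c$ is a sum of at most $r$ disjointly supported atoms of $\cA'$ with total cost at most $c + r\log(8R)$.
\end{lemma}

\begin{proof}
Call two atoms adjacent if their supports intersect. For each finite connected multiset of atoms with nonzero sum, include this sum in $\cA'$. Its cost is the sum of $c(u)+\log(8R)$ over the multiset. The required representation is obtained by splitting a given multiset into connected components.

To check \eqref{kraft}, fix $i$. A connected multiset of size $r$ whose sum is nonzero at $i$ has a spanning tree rooted at an atom that is nonzero at $i$. There are at most $4^r$ shapes of rooted trees with $r$ vertices. For a given shape, we sum $\prod 2^{-c(u)}$ over all labelings by atoms, starting from the leaves. By \eqref{kraft}, the atoms adjacent to a given parent contribute at most $R$, and the root contributes at most $1$. So the sum in \eqref{kraft} for $\cA'$ is at most $\sum_{r \ge 1} 4^r R^r (8R)^{-r} = 1$.
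\end{proof}

\begin{lemma}[Counting] \label{counting}
Let $0<q \le 1/2$. In any dictionary, the number of multisets of atoms with total cost at most $qm$ is at most $2^{qm(4+\log(1/q))}$.
\end{lemma}

\begin{proof}
Summing \eqref{kraft} over $i$ gives $\sum_u 2^{-c(u)} \le m$. Since $c(u) \ge 1$, we have $q^{c(u)} \le 2q \cdot 2^{-c(u)}$. Using $(1-z)^{-1} \le 4^z$ for $0 \le z \le 1/2$, we bound the number of multisets by
$$
q^{-qm} \prod_u \big(1-q^{c(u)}\big)^{-1} \le q^{-qm} \, 4^{2qm}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{structure}]
We apply Lemma~\ref{orthogonality}. From now on, all indices in $[m]$ are restricted to $\Omega$, and atoms vanish outside $\Omega$. Let $b_i$ denote the rows of $B$, and put
$$
\rho = \g/\La, \qquad T = \La/\g^2, \qquad S_0 = 0.
$$
Note that $\log T \lesssim \La$. Fix $x \in \cD$. The dictionaries constructed below will not depend on $x$.

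\smallskip
{\bf Step 1: a short combination of rows.}
We use the perceptron iteration \cite{No}, starting from $z=0$. As long as $|\ip{b_i}{x-z}|>\g$ for some $i \in \Omega$, add $\pm\rho b_i$ to $z$, with the sign of this inner product. Each step decreases $\|x-z\|_2^2$ by at least $2\rho\g - \rho^2\La = 1/T$. The process therefore stops after at most $T$ steps. By Lemma~\ref{orthogonality}(i), we obtain $\alpha \in \Z^\Omega$ with
$$
\|\alpha\|_1 \le T, \qquad \|Ax - \rho BB^T\alpha\|_\infty \le 2\g.
$$
Define
$$
U_j = Ax - \rho S_j \alpha, \qquad M_j = S_{j+1}-S_j,
$$
so that $U_0 = Ax$ and $U_j = U_{j+1} + \rho M_j\alpha$ for $0 \le j \le k$. The entries of $BB^T - S_{k+1}$ are bounded by $\La^{-2k-1}+\g^3 \le 2\g^2$. Since $\rho T = 1/\g$, this gives
\begin{equation} \label{top}
\|U_{k+1}\|_\infty \le 4\g.
\end{equation}
At most $\g^{-4p}$ coordinates of $Ax$ exceed $\g$ in absolute value, and $S_j\alpha$ has at most $TR_j$ nonzero coordinates. Thus
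\begin{equation} \label{U sparse}
|\{ i : |U_j(i)|>\g \}| \le \bar R_j := \g^{-4p} + TR_j, \qquad \log \bar R_j \lesssim \La^{j+1}.
\end{equation}

\smallskip
{\bf Step 2: fewer columns at higher levels.}
The columns of $M_j$ become more expensive to name as $j$ grows, so we need to use fewer of them. Let $g_0=1$, and for $j \ge 1$ let $g_j$ be the largest power of $2$ not exceeding $\La^{j-1}$. We claim that for $0 \le j \le k$ there is $\alpha_j \in g_j\Z^\Omega$ with
\begin{equation} \label{rounding}
\|\alpha_j\|_1 \le T, \qquad \|M_j(\alpha-\alpha_j)\|_\infty \lesssim 1.
\end{equation}

For $j \le 1$ take $\alpha_j=\alpha$. Let $j \ge 2$, and put $P = [P_j, P_{j+1}]$ and $Q = [Q_j, -Q_{j+1}]$. Their rows have squared norms at most $2\La^{1-2j}$, and the entries of $M_j - PQ^T$ are bounded by $2\g^3$. Let $\Omega_j$ be the union of the supports of the columns of $M_j$ indexed by $\supp\alpha$. Then $|\Omega_j| \le 2TR_{j+1} \le 2^{O(\La^{j+2})}$.

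We round $\alpha$ one binary digit at a time, as in \cite{LSV}. Suppose that the current vector $\beta$ lies in $g\Z^\Omega$. By \eqref{balancing}, there is a vector $\chi$, equal to $\pm1$ where $\beta/g$ is odd and to zero elsewhere, such that
$$
\max_{i \in \Omega_j} |(PQ^T\chi)(i)| \lesssim \La^{1-2j}\La^{(j+2)/2} = \La^{2-3j/2}.
$$
Both vectors $\beta \pm g\chi$ lie in $2g\Z^\Omega$ and are supported in $\supp\beta$. The average of their $\ell_1$ norms is $\|\beta\|_1$, and we continue with one whose norm is at most $\|\beta\|_1$. Doing this for $g=1,2,4,\ldots,g_j/2$ produces $\alpha_j$.

The vector $M_j(\alpha-\alpha_j)$ vanishes outside $\Omega_j$. On $\Omega_j$ it is bounded by $O(g_j\La^{2-3j/2}) + 4\g^3T \lesssim 1$. This proves \eqref{rounding}. In particular, $\rho M_j\alpha_j$ is a sum of at most $T/g_j \le 2T\La^{1-j}$ columns of the matrices $\pm\rho g_jM_j$.

\smallskip
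{\bf Step 3: construction of the dictionary.}
By downward induction on $j = k+1,\ldots,0$, we construct dictionaries $\cA_j$ and vectors $V_j$ such that:
\begin{enumerate}
\item[(a)] $V_j$ is a sum of $O(T\La^{1-j})$ disjointly supported atoms of $\cA_j$, with total cost $O(T\La^3)$;
\item[(b)] $\|V_j-U_j\|_\infty \lesssim \g$ and $|\supp V_j| \le \bar R_j$.
\end{enumerate}
By \eqref{top}, we can start with the empty dictionary and $V_{k+1}=0$.

Suppose that $\cA_{j+1}$ and $V_{j+1}$ are given. Let $\cA$ consist of two kinds of atoms. The first are the atoms of $\cA_{j+1}$ with supports of size at most $\bar R_{j+1}$, with their costs increased by $1$. The second are the nonzero columns of $\pm\rho g_jM_j$, with cost $\log(8R_{j+1})$. Each row and each column of $M_j$ has at most $2R_{j+1}$ nonzero entries. So each kind contributes at most $1/2$ to \eqref{kraft}, and all supports have size at most $\bar R_{j+1}$.

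By the induction hypothesis and Step~2, the vector
$$
V' = V_{j+1} + \rho M_j\alpha_j
$$
is a sum of $O(T\La^{1-j})$ atoms of $\cA$. Lemma~\ref{merging} writes it as a sum of no more than this number of disjointly supported atoms of $\cA'$. Their total cost is
$$
O(T\La^3) + O(T\La^{1-j}) \cdot O(\La^{j+2}) = O(T\La^3).
$$
By (b) and \eqref{rounding}, we have $\|V'-U_j\|_\infty \le C_j\g$, where $C_j$ depends only on $p$, $k$ and $j$.

In every atom of $\cA'$, replace by zero the entries of absolute value at most $(C_j+1)\g$, and remove the atoms that become zero. This preserves \eqref{kraft} and defines $\cA_j$. Let $V_j$ be obtained from $V'$ by the same truncation. Since the atoms of $V'$ are disjointly supported, (a) holds. Next, $\|V_j-U_j\|_\infty \le (2C_j+1)\g$. Finally, $V_j(i) \ne 0$ implies $|U_j(i)|>\g$, so (b) follows from \eqref{U sparse}.

This completes the induction. Since $U_0=Ax$ and $T\La^3 \lesssim \g^{-2-4/k}$, the dictionary $\cA_0$ and the vector $V=V_0$ are as required.
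\end{proof}

\section{Sign vectors for $p>2$} \label{s: large p}

We return to the subspace $X$ and the cone $\cC$ of Section~\ref{s: separation}.

\begin{proposition} \label{large p}
Let $p>2$, and let $C_p$ be sufficiently large. If $\eta := C_p(n^{p/2}/m)^{1/5}<1$, then some sign vector is not $\eta$-representable.
\end{proposition}

\begin{proof}
Choose an integer $k = k(p) \ge 8$ so large that $\sigma = 1/k$ satisfies
\begin{equation} \label{sigma}
p - 2\sigma - (1+\sigma)(2+4\sigma) \ge \sigma.
\end{equation}
This is possible because $p>2$. Put
$$
D = 10^{-p} m/n^{p/2}, \qquad \delta = D^{-1/5}.
$$
By choosing $C_p$ large, we can make $\delta/\eta$, and hence also $\delta$, smaller than any given constant depending on $p$.

\smallskip
{\bf Step 1: normalization.}
Represent $X$ as the range of a matrix $A$ as in Theorem~\ref{lewis}. Taking traces gives $\sum_i \|a_i\|_2^p = n$. By H\"older's inequality,
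$$
\|A\|_\HS^2 \le m(n/m)^{2/p}, \qquad
\|x\|_2^2 = \sum_i \|a_i\|_2^{p-2}\ip{a_i}{x}^2 \le n^{1-2/p}\|Ax\|_p^2.
$$
After multiplying $A$ by $(m/n)^{1/p}/10$, we have
$$
\|A\|_\HS^2 \le m/100, \qquad \|Ax\|_p^p \ge D\|x\|_2^p \quad \text{for } x \in \R^n.
$$
The set $\Omega' = \{i : \|a_i\|_2 \le 1\}$ then omits at most $m/100$ indices.

Consider $y \in \cC$ with $\|y\|_1 \le m$. By normalizing its terms, we can write
\begin{equation} \label{mixture}
y = \frac{m}{D}\, \E |Ax|^p,
\end{equation}
where the random vector $x$ takes finitely many values and satisfies $\|Ax\|_p^p \le D$. It follows that $\|x\|_2 \le 1$, and so $|Ax| \le 1$ on $\Omega'$. We shall approximate all such $y$ by the elements of one small set.

\smallskip
{\bf Step 2: decomposition by magnitude.}
Let $h$ range over those of the numbers $1, \frac12, \frac14, \ldots$ which satisfy $h^p \ge \delta D/m$. Put
$$
\varphi_h(t) = \min(|t|,h)^p - \min(|t|,h/2)^p, \qquad
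y_h = \frac{m}{D}\, \E \varphi_h(Ax).
$$
The function $\varphi_h$ vanishes on $[-h/2,h/2]$ and is $ph^{p-1}$-Lipschitz. It also satisfies $0 \le \varphi_h(t) \le \min(h^p,|t|^p)$. For $|t| \le 1$, the sum $\sum_h \varphi_h(t)$ differs from $|t|^p$ by at most $\delta D/m$. Therefore
\begin{equation} \label{remainder}
\Big\| y - \sum_h y_h \Big\|_{\ell_1(\Omega')} \le \delta m.
\end{equation}

\smallskip
{\bf Step 3: random selection.}
Fix $h$ and set
$$
\delta_h = \delta h^\sigma, \qquad r_h = \Big\lceil \frac{mh^p}{D\delta_h^2} \Big\rceil \le \frac{2mh^p}{D\delta_h^2}.
$$
The inequality holds because $mh^p/D \ge \delta \ge \delta_h^2$. Let $x_1,\ldots,x_{r_h}$ be independent copies of $x$, and put
$$
\bar y_h = \frac{m}{Dr_h} \sum_{l=1}^{r_h} \varphi_h(Ax_l).
$$
This vector has mean $y_h$. Since $\varphi_h(t)^2 \le h^p|t|^p$, it follows from \eqref{mixture} that the variance of its $i$-th coordinate is at most
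$$
\frac{mh^p}{Dr_h}\, y(i) \le \delta_h^2\, y(i).
$$
Hence $\E\|\bar y_h - y_h\|_1 \le \delta_h \sum_i \sqrt{y(i)} \le \delta_h m$. We fix a realization with $\|\bar y_h - y_h\|_1 \le \delta_h m$.

\smallskip
{\bf Step 4: replacing the selected vectors by atoms.}
Apply Proposition~\ref{structure} with $\g = \delta_h h$. It gives a set $\Omega_h$ and a dictionary, neither of which depends on $y$. Each $x_l$ belongs to $\cD$, since $D^{1/p} \le \delta^{-3} \le \g^{-3}$. Let $V_l$ be the corresponding sum of atoms.

On $\Omega_h$ we have $|V_l - Ax_l| \lesssim \delta_h h$, and this error is at most $h/4$ when $\delta$ is small. So $\varphi_h(V_l)$ and $\varphi_h(Ax_l)$ can differ on $\Omega_h$ only where $|Ax_l| \ge h/4$. There are at most $D(4/h)^p$ such coordinates. The Lipschitz bound gives
$$
\|\varphi_h(V_l) - \varphi_h(Ax_l)\|_{\ell_1(\Omega_h)} \lesssim \delta_h D.
$$
Consequently, the vector $\hat y_h = \frac{m}{Dr_h}\sum_l \varphi_h(V_l)$ satisfies
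\begin{equation} \label{one scale}
\|\hat y_h - y_h\|_{\ell_1(\Omega_h)} \lesssim \delta h^\sigma m.
\end{equation}

Since the atoms of $V_l$ have disjoint supports, $\varphi_h(V_l)$ is the sum of $\varphi_h(u)$ over these atoms. Thus $\hat y_h$ is determined by the multiset of all atoms that occur in $V_1,\ldots,V_{r_h}$. By \eqref{sigma}, its total cost is at most a constant multiple of
$$
r_h \g^{-2-4\sigma} \le 2m\delta^3h^{p-2\sigma} (\delta h^{1+\sigma})^{-2-4\sigma} \le 2m\delta^{1/2}h^\sigma.
$$
By Lemma~\ref{counting}, the logarithm of the number of possible vectors $\hat y_h$ is $O(m\delta^{1/4}h^{\sigma/2})$.

\smallskip
{\bf Step 5: counting sign vectors.}
Let $\Omega = \Omega' \cap \bigcap_h \Omega_h$, and let $\cN$ be the set of all possible sums $\hat y = \sum_h \hat y_h$. Summing the geometric series in $h$, we find for small $\delta$ that
$$
m-|\Omega| \le \frac{m}{100} + O(\delta^\sigma m) \le \frac{m}{50}, \qquad
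\log|\cN| \le O(\delta^{1/4}m) \le \frac{m}{10}.
$$
By \eqref{remainder} and \eqref{one scale}, every $y \in \cC$ with $\|y\|_1 \le m$ is within distance $O(\delta m)$ of $\cN$ in $\ell_1(\Omega)$.

Now let $s$ be $\eta$-representable, with $y,y'$ as in \eqref{representable}. Approximate $\eta y$ and $\eta y'$ by $\hat y, \hat y' \in \cN$. The vectors $\hat y-\hat y'$ and $\eta(y-y')$ differ by $\eta$ or more on at most $O(\delta m/\eta) \le m/50$ coordinates of $\Omega$. Hence $s$ agrees with the vector of signs of $\hat y-\hat y'$ (with zeros counted as positive) on all but
$$
\frac{m}{8} + \frac{m}{50} + \frac{m}{50} < \frac{m}{6}
$$
coordinates. A Hamming ball of radius $m/6$ has at most $2^{2m/3}$ points. The number of $\eta$-representable vectors is therefore at most $|\cN|^2 \, 2^{2m/3} < 2^m$.
\end{proof}

\section{Embedding subspaces of $L_p$} \label{s: conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
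Let $(d,\beta) = (n,2)$ if $p \le 2$, and $(d,\beta) = (n^{p/2},5)$ if $p>2$. Suppose that $\eta = C_p(d/m)^{1/\beta}<1$. Propositions~\ref{separation}, \ref{small p} and \ref{large p} then give weights $w_i$, at most $15m/16$ of which are nonzero, that satisfy \eqref{sparsifier} with error $\eta$. The map $v \mapsto (w_i^{1/p}v(i))_{i :\, w_i>0}$ takes $X$ to an $n$-dimensional subspace with fewer coordinates, to which the same argument applies.

We repeat this while the number of coordinates exceeds $N := C_p' d/\e^\beta$, where $C_p'$ is large. Let $m_0 > m_1 > \cdots > m_r > N$ be the numbers of coordinates at the start of these steps. Since $m_{l+1} \le 15m_l/16$, the errors $\eta_l = C_p(d/m_l)^{1/\beta}$ satisfy
$$
\sum_{l=0}^r \eta_l \le C_p \Big(\frac{d}{N}\Big)^{1/\beta} \sum_{l \ge 0} \Big(\frac{15}{16}\Big)^{l/\beta} \le \frac{\e}{2}.
$$
In particular $\eta_l<1$, so every step is allowed. Moreover, $\prod_l(1-\eta_l) \ge 1-\e$ and $\prod_l(1+\eta_l) \le e^{\e/2} \le 1+\e$. The products of the weights from all steps therefore satisfy \eqref{sparsifier}, and at most $N$ of them are nonzero.
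\end{proof}

\begin{proof}[Proof of Corollary~\ref{embedding}]
Approximate a basis of the given subspace of $L_p$ by simple functions. This embeds the subspace into $\ell_p^m$ for some finite $m$, with distortion as close to $1$ as we wish. Now apply Theorem~\ref{main} with $c_p\e$ in place of $\e$, where $c_p>0$ is small enough. The matching lower bound is \eqref{lower}.
\end{proof}

\end{document}
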